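\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\IN}{\mathbb{N}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\eins}{\mathbf{1}}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\Cs}{\mathrm{C}^*}
\newcommand{\cstar}{$\mathrm{C}^*$}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\rr}{\operatorname{rr}}
\newcommand{\gr}{\operatorname{gr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{nota}[theorem]{Notation}
\newtheorem{rem}[theorem]{Remark}
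\newtheorem{question}[theorem]{Question}

\title[Generator rank 1 for $\CZ$-stable \cstar-algebras]{Generator rank 1 and real rank at most 1 for $\CZ$-stable \cstar-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the generator rank and the real rank of \cstar-algebras that absorb the Jiang--Su algebra $\CZ$. We show that a generic element of a separable $\CZ$-stable \cstar-algebra is a generator, with no assumption of unitality, simplicity, nuclearity or the UCT. It follows that every $\CZ$-stable \cstar-algebra has real rank at most one. The main tool is a two-coloured perturbation of a self-adjoint element that confines parts of its spectrum to prescribed places in the absorbed tensor factor. We also treat stable \cstar-algebras, and give applications to algebras of finite nuclear dimension and to multiplier algebras.
\end{abstract}

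\maketitle
\setcounter{section}{-1}

\section{Introduction}
\noindent
Tensoring with the Jiang--Su algebra tends to make noncommutative dimensions collapse. For nuclear dimension this is now well understood, see \cite{CETWW} for simple algebras and the recent preprint \cite{OAI} for the general case. Less is known about two dimension theories that also make sense for non-nuclear algebras: the real rank of Brown and Pedersen \cite{BP}, and Thiel's generator rank \cite{T1}, which dominates it. A separable \cstar-algebra of generator rank one is not only singly generated, but has a dense $G_\delta$-set of generators.

Olsen and Zame \cite{OZ} proved that separable stable \cstar-algebras and separable unital UHF-stable ones are singly generated. Thiel and Winter \cite{TW} extended this to separable, unital, $\CZ$-stable \cstar-algebras. Density of generators is a stronger property: Villadsen algebras can be singly generated \cite{LNR}, and yet some of them have large real rank \cite{V}. Thiel established generator rank one for $\CZ$-stable algebras that have real rank zero \cite{T2} or are approximately subhomogeneous \cite{T3}. The weaker conclusion of real rank at most one is known for stable algebras \cite{BE}, for $\CO_\infty$-stable algebras \cite{Ph}, and for simple unital $\CZ$-stable algebras \cite{R2}. Thiel's work raises the question whether all $\CZ$-stable \cstar-algebras have generator rank one, or at least real rank at most one, see \cite{T2,T3}. To our knowledge both questions have remained open. We answer both affirmatively in \ref{main}. In particular, the theorem of Thiel and Winter holds without a unit.

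Our starting point is the method of Barlak, Enders, Matui, Szab\'o and Winter \cite[2.1, 3.3]{BEMSW}. They pass a $K$-theoretic obstruction along a chain of projections instead of trying to remove it, and they use two overlapping pieces $h$ and $\eins-h$ of an absorbed tensor factor, each of which can be handled in a simpler algebra. For us the obstruction is spectral flow. If a self-adjoint matrix $\kappa(s)$ stays close to the scalar $s$, then all of its eigenvalues have to cross any given level as $s$ increases. In the first part of this paper, we hand the eigenvalues one at a time to a fixed coordinate, so that every crossing takes place there. This already shows that separable stable \cstar-algebras have generator rank one.

The second part deals with $\CZ$. We perform the matrix construction on each of two overlapping pieces of a dimension drop algebra. The result is a small perturbation $a'$ of a given self-adjoint element $a\otimes\eins\in A\otimes\CZ$, together with several functions of $a'$ between which all elements of $A\otimes\eins$ have vanishing blocks. Arbitrary elements of $A$ can be written into these blocks by a small perturbation of a second self-adjoint element, and then be recovered exactly. Storing generators in off-diagonal blocks is an old device, used in \cite{OZ}, and spreading out from a full element is a feature of \cite{TW}. The two-coloured passage from matrix algebras to $\CZ$ also appears in \cite{MS}. The new ingredient is the confinement of the spectrum, which lets us start from an arbitrary pair of self-adjoint elements.

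As a first application, generic elements are generators in all simple, separable, non-elementary \cstar-algebras of finite nuclear dimension, whether or not they satisfy the UCT. As a second application, the multiplier algebra and the corona of a separable $\CZ$-stable \cstar-algebra have real rank at most one.

\section{Preliminaries}

\begin{nota} The following conventions are in force throughout.
\begin{itemize}
\item $A^+$ is the \cstar-algebra $A$ with a new unit adjoined, and $A_\sa$ is the self-adjoint part of $A$. The algebra $\Cs(S)$ generated by a set $S$ need not contain a unit.
\item We write $a=_\eps b$ for $\|a-b\|\leq\eps$, and $a\in_\eps B$ for $\dist(a,B)\leq\eps$.
\item The matrix units of $M_n$ are $e_{ij}$ for $0\leq i,j<n$, and $e_i=e_{ii}$.
\item $\chi_V(x)$ is the spectral projection of a self-adjoint matrix $x$ for $V\subset\IR$.
\item If $D$ is unital, $K:\IR\to D_\sa$ is continuous and $a\in A_\sa$, then $K(a)\in A^+\otimes D$ denotes the restriction of $K$ to $\Sp(a)$, viewed as an element of $\Cs(\eins,a)\otimes D$. Note that $f(K(a))=(f\circ K)(a)$ for continuous $f$.
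\item $Z_{k,l}$ is the algebra of all $f\in C([0,1],M_k\otimes M_l)$ with $f(0)\in M_k\otimes\eins$ and $f(1)\in\eins\otimes M_l$.
\item $A$ is called $\CZ$-stable if $A\cong A\otimes\CZ$.
\end{itemize}
\end{nota}

We first recall the two ranks, see \cite{BP} and \cite{T1}.

\begin{defi}
Let $A$ be a \cstar-algebra and let $\tilde A$ be its minimal unitization. Then $\rr(A)\leq d$ if the tuples $(a_0,\dots,a_d)$ for which $\sum_j a_j^2$ is invertible are dense in $\tilde A_\sa^{d+1}$. If $A$ is separable, then $\gr(A)\leq d$ if the tuples that generate $\tilde A$ as a \cstar-algebra are dense in $\tilde A_\sa^{d+1}$.
\end{defi}

The algebra $\CZ$ from \cite{JS} is simple and unital and has a unique tracial state $\tau$. We write $d_\tau(x)=\lim_k\tau(x^{1/k})$ for $x\geq0$. The following is all that we need to know about $\CZ$.

\begin{theorem}\label{facts}
\begin{itemize}
\item[(1)] For coprime $k,l\geq2$, there is a unital embedding $Z_{k,l}\subset\CZ$ with $\tau(f)=\int_0^1\operatorname{tr}(f(t))\,dt$, where $\operatorname{tr}$ is the normalized trace.
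\item[(2)] If $x,y\in\CZ$ are positive with $d_\tau(x)<d_\tau(y)$, and $\lambda>0$, then there is $v\in\overline{y\CZ}$ with $v^*v=(x-\lambda)_+$.
\item[(3)] If $A$ is $\CZ$-stable, $F\subset A$ is finite and $\eps>0$, then there is a $*$-homomorphism $\sigma:A\otimes\CZ\to A$ with $\sigma(x\otimes\eins)=_\eps x$ for all $x\in F$.
\end{itemize}
\end{theorem}

For (1) see \cite[Section 2]{R2} and \cite[Section 3]{RW}. Part (2) is strict comparison \cite{R2} combined with \cite[2.4]{R1}. Part (3) holds because $\CZ$ is strongly self-absorbing \cite{JS,ToW}.

The next lemma reduces everything to a local problem. Its Baire category argument is the one from \cite{T1}.

\begin{lemma}\label{baire}
Let $A$ be a separable \cstar-algebra without characters. Suppose that for all $a,b\in A_\sa$, $c\in A$ and $\eps>0$ there are $a',b'\in A_\sa$ with
\[
a'=_\eps a,\qquad b'=_\eps b,\qquad c\in_\eps\Cs(a',b').
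\]
Then the generators of $A$ form a dense $G_\delta$-set. Moreover, the pairs $(x,y)$ that generate $A^+$ and make $x^2+y^2$ invertible are dense in $(A^+_\sa)^2$. In particular, $\gr(A)\leq1$ and $\rr(A)\leq1$.
\end{lemma}
\begin{proof}
Let $(c_k)_k$ be dense in $A$. The set of pairs $(a,b)\in A_\sa^2$ with $\dist(c_k,\Cs(a,b))<1/l$ is open, since the inequality is witnessed by a polynomial. It is dense by assumption. The intersection of these sets over $k,l\in\IN$ consists of the pairs for which $a+ib$ generates $A$. This proves the first claim.

Let $(a,b)$ be such a pair, let $(\alpha,\beta)\in\IR^2\setminus\{0\}$, and put $x=\alpha\eins+a$ and $y=\beta\eins+b$. Pairs of this form are dense in $(A^+_\sa)^2$. If $x^2+y^2$ is not invertible, then some state $\omega$ on $A^+$ vanishes on it. Then $\omega(x)=\omega(y)=0$, and $x,y$ lie in the multiplicative domain of $\omega$. So $\omega$ is a character on $\Cs(\eins,x,y)=A^+$. It must vanish on $A$, which gives the contradiction $\alpha=\beta=0$. Thus $x^2+y^2$ is invertible. Hence $\Cs(x,y)$ contains $\eins$, and therefore equals $A^+$. The last claim follows because $\tilde A$ is a quotient of $A^+$.
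\end{proof}

We say that $(u,u')$ is a \emph{pair of local units} for a subset $F\subset A$ if $u,u'\in A$ are positive contractions with $u'u=u$ and $ux=xu=x$ for all $x\in F$. Every finite set has such a pair after an arbitrarily small perturbation that preserves self-adjointness. Indeed, choose $g_0,g_1,g_2\in C_0((0,1])$ with values in $[0,1]$ such that $g_1g_0=g_0$, $g_2g_1=g_1$ and $1-g_0(t)\leq2(1-t)$. Take $e$ far out in an approximate unit, replace each $x$ by $g_0(e)xg_0(e)$, and put $u=g_1(e)$ and $u'=g_2(e)$.

\begin{lemma}\label{local}
Let $(u,u')$ be a pair of local units for $a\in A_\sa$, and let $D$ be unital. Let $a_1\in\Cs(\eins,a)\otimes D$ and $b'\in\overline{uAu}\otimes D$ be self-adjoint. Then $a'=(u'\otimes\eins)a_1$ is a self-adjoint element of $A\otimes D$ with $\|a'-a\otimes d\|\leq\|a_1-a\otimes d\|$ for all $d\in D$, and
\[
f(a_1)\,b'\,g(a_1)\in\Cs(a',b')\quad\text{for all continuous }f,g.
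\]
\end{lemma}
\begin{proof}
We have $u'a=au'=a$, so $u\otimes\eins$ and $u'\otimes\eins$ commute with $a_1$. This gives the first two claims. Since $(a')^k(u\otimes\eins)=a_1^k(u\otimes\eins)$ for all $k\geq0$, we get $f(a')(u\otimes\eins)=f(a_1)(u\otimes\eins)$, and likewise for $g$. Hence $f(a_1)b'g(a_1)=f(a')b'g(a')$.
\end{proof}

\section{Confining spectral flow in matrix algebras}
\noindent
In this section, we construct paths of self-adjoint matrices whose eigenvalues cross the integers only in prescribed coordinates. They will be used once for stable algebras, and twice in the third section.

\begin{defi}\label{admissible}
Let $m\geq2$ and $n\geq2m$. For $0\leq i<m$, put
\[
q_i=e_i+e_{m+i}\in M_n\qquad\text{and}\qquad V_i=\{s\in\IR\mid\dist(s,i+m\IZ)\leq\tfrac14\}.
\]
A self-adjoint matrix $x\in M_n$ is \emph{admissible} if
\[
\chi_{V_i}(x)\leq q_i\qquad\text{and}\qquad e_i\leq\chi_{i+m\IZ}(x)\qquad\text{for all }0\leq i<m.
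\]
It is \emph{standard} if $x=\diag(x_0,\dots,x_{n-1})$ with $x_i\in i+m\IZ$ for $i<m$ and $x_j\in\frac12+\IZ$ for $j\geq m$.
\end{defi}

Standard matrices are admissible, and both classes are invariant under adding $m\eins$. One should think of the coordinate $m+i$ as a gate through which eigenvalues pass the levels in $i+m\IZ$.

\begin{lemma}\label{gates}
Any two standard matrices are joined by a path of admissible matrices. If their first $m$ entries agree, then the path can be chosen so that its first $m$ rows and columns are constant.
\end{lemma}
\begin{proof}
We describe three reversible moves between standard matrices.

(a) For $j,j'\geq m$, we can interchange $x_j$ and $x_{j'}$ by rotating the corresponding coordinate plane. The eigenvalues in this plane lie in no $V_i$, so the path is admissible.

(b) If $l\in i+m\IZ$ and $x_{m+i}=l-\frac12$, then we can move this entry linearly to $l+\frac12$. It meets no $V_{i'}$ with $i'\neq i$, and $e_{m+i}\leq q_i$, so the path is admissible.

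Now let $j\geq m$ and $x_j=l-\frac12$, where $l\in i+m\IZ$. We interchange $x_j$ with $x_{m+i}$, apply (b), and interchange again. This raises $x_j$ by one and changes nothing else. So the entries $x_j$ with $j\geq m$ can be given arbitrary values in $\frac12+\IZ$ without touching the first $m$ rows and columns. This proves the second claim.

(c) Let $i<m$, $x_i=l$ and $l'\in i+m\IZ$. By the above, we may assume $x_{m+i}=l'-\frac12$. Move this entry linearly to $l'$. Then interchange the entries in the positions $i$ and $m+i$ by a rotation. During the rotation, the spectral projections for $V_i$ and for $i+m\IZ$ both equal $q_i$, and those for the other indices do not change. Finally, move the entry in position $m+i$ from $l$ to $l+\frac12$. This admissible path ends at a standard matrix in which $x_i$ has become $l'$ and the other entries with index below $m$ are unchanged. The first claim follows.
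\end{proof}

\begin{cor}\label{kappa}
For $m\geq2$ and $n\geq2m$, there is a constant $M$ with the following property. For every $\delta>0$, there is a continuous map $\kappa:\IR\to(M_n)_\sa$ such that $\kappa(s)=_{\delta M}s\eins$ and $\delta^{-1}\kappa(s)$ is admissible for all $s\in\IR$.
\end{cor}
\begin{proof}
Let $x$ be standard. By \ref{gates}, there is an admissible path $\kappa_1:[0,m]\to M_n$ from $x$ to $x+m\eins$. Extend it to $\IR$ by $\kappa_1(s+m)=\kappa_1(s)+m\eins$. The continuous function $\|\kappa_1(s)-s\eins\|$ is periodic, hence bounded by some $M$. Put $\kappa(s)=\delta\kappa_1(s/\delta)$.
\end{proof}

Our first application shows how such paths are used, in a case where no second colour is needed.

\begin{theorem}\label{stable}
Let $A$ be a separable stable \cstar-algebra. Then $\gr(A)\leq1$, and a generic element of $A$ is a generator.
\end{theorem}
\begin{proof}
We verify the condition of \ref{baire}. Write $A=A_1\otimes\CK$. After a perturbation, $a,b,c$ lie in a corner $D=M_k(A_1)$ and have a pair of local units $(u,u')$ in $D$. Put $c_1=u$, and choose positive generators $c_2,\dots,c_r$ of $A_0=\Cs(b,c)$. Let $m=r+1$ and $n=4m$. We view $D\otimes M_n$ as a subalgebra of $A$ in such a way that $D$ becomes $D\otimes e_{n-1}$.

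For $s\notin(-\frac12,m-\frac12)$, put $\kappa(s)=\diag(0,1,\dots,m-1,\frac12,\dots,\frac12,s)$. Fill in the remaining interval with a path from the second part of \ref{gates}. Then $\|\kappa(s)-se_{n-1}\|$ is bounded, so $a_1=\delta\kappa(a/\delta)=_\eps a\otimes e_{n-1}$ for small $\delta>0$. For $0\leq i<m$, let $f_i:\IR\to[0,1]$ be continuous and supported in $[i-\frac14,i+\frac14]$, with $f_i(i)=1$. Then $W_i=f_i(a_1/\delta)$ satisfies
\[
\eins\otimes e_i\leq W_i\leq\eins\otimes q_i.
\]
Let $j_1,\dots,j_n$ be the list $0,2m,1,2m+1,\dots,2m-1,4m-1$, and let $J$ be the sum of all $e_{j_lj_{l+1}}$ and their adjoints. Then $q_iJq_0=0=q_ie_{n-1}$ for all $i<m$. Put $a'=(u'\otimes\eins)a_1$ and
\[
b'=b\otimes e_{n-1}+\gamma\Bigl(u\otimes J+\sum_{i=1}^rc_i\otimes(e_{i0}+e_{0i})\Bigr),
\]
where $\gamma>0$ is so small that $b'=_\eps b\otimes e_{n-1}$. By \ref{local}, we have $a'=_\eps a\otimes e_{n-1}$, and $B=\Cs(a',b')$ contains $W_ib'W_0=\gamma c_i\otimes e_{i0}$ for $1\leq i\leq r$. Therefore $B$ contains $b''=b\otimes e_{n-1}+\gamma u\otimes J$. Taking absolute values, we also get $A_0\otimes e_0\subset B$. For $x\in A_0$ and $l<n$,
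\[
(x\otimes e_{0j_l})\,b''=\gamma x\otimes(e_{0j_{l-1}}+e_{0j_{l+1}}),
\]
where the first summand is absent if $l=1$. By induction, $A_0\otimes e_{0j_l}\subset B$ for all $l\leq n$. Hence $A_0\otimes e_{n-1}\subset B$, and in particular $c\otimes e_{n-1}\in B$.
\end{proof}

\section{The generator rank of $\CZ$-stable \cstar-algebras}
\noindent
Since $\CZ$ contains no unital matrix algebra of size larger than one, \ref{kappa} does not apply to it directly. Instead, we use it on each of two overlapping pieces of a dimension drop algebra.

Throughout this section, $m\geq2$ is an integer and
\[
n=2m,\qquad N=n(n+1),\qquad\eta=\frac1{11N},\qquad R=Z_{n,n+1}\subset\CZ,
\]
with the embedding from \ref{facts}(1). We use the projections $e_i$ and $q_i$ in both $M_n$ and $M_{n+1}$. We also put
\[
Q=\sum_{i<m}q_i\otimes q_i\qquad\text{and}\qquad\phi(t)=\bigl(\min(t,1-t)-\eta\bigr)_+.
\]
Note that $\phi\cdot T\in R$ for every $T\in M_n\otimes M_{n+1}$.

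\begin{lemma}\label{twocolours}
For every $\eps>0$, there are continuous maps $K:\IR\to R_\sa$ and $F_0,\dots,F_{m-1}:\IR\to[0,1]$ such that for all $s\in\IR$ and $i<m$ we have $K(s)=_\eps s\eins$ and
\begin{itemize}
\item[(1)] $F_i(K(s))(t)\leq q_i\otimes\eins$\quad for $t\leq1-\eta$,
\item[(2)] $F_i(K(s))(t)\leq\eins\otimes q_i$\quad for $t\geq\eta$,
\item[(3)] $F_i(K(s))(t)\geq e_i\otimes e_i$\quad for $\eta\leq t\leq1-\eta$.
\end{itemize}
\end{lemma}
\begin{proof}
By \ref{kappa}, choose $0<\delta\leq\eps$ and $\kappa:\IR\to M_n$ such that $\kappa(s)=_{\eps/2}s\eins$ and $\kappa(s)/\delta$ is admissible for all $s$. Then choose $\delta'>0$ and $\kappa':\IR\to M_{n+1}$ such that $\kappa'(s)=_{\delta/16}s\eins$ and $\kappa'(s)/\delta'$ is admissible for all $s$. The two colours are
\[
h(t)=\min\bigl(1,(1-t)/\eta\bigr)\qquad\text{and}\qquad h'(t)=\min(1,t/\eta).
\]
Define
\begin{align*}
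x=x(s,t)&=h(t)\kappa(s)+(1-h(t))s\eins\ \in M_n,\\
K(s)(t)&=h'(t)\kappa'(x)+(1-h'(t))\,x\otimes\eins\ \in M_n\otimes M_{n+1}.
\end{align*}
This is jointly continuous in $(s,t)$. We have $K(s)(0)=x\otimes\eins$. At $t=1$ the matrix $x$ is the scalar $s$, so $K(s)(1)=\eins\otimes\kappa'(s)$. Thus $K(s)\in R$.

Fix $s$ and $t$. Then
\[
K(s)(t)=\sum_{\lambda\in\Sp(x)}\chi_{\{\lambda\}}(x)\otimes K_\lambda,\qquad K_\lambda=h'(t)\kappa'(\lambda)+(1-h'(t))\lambda\eins.
\]
As $K_\lambda=_{\delta/16}\lambda\eins$ and $x=_{\eps/2}s\eins$, we get $K(s)=_\eps s\eins$.

Choose continuous functions $f_i,f_i':\IR\to[0,1]$ as follows. The function $f_i$ equals $1$ within distance $\delta/16$ of $\delta(i+m\IZ)$, and vanishes beyond distance $\delta/8$ from this set. The function $f_i'$ equals $1$ on $\delta'(i+m\IZ)$ and vanishes outside $\delta'V_i$. Put $F_i=f_if_i'$.

We have $f_i(K_\lambda)=\eins$ for $\lambda\in\delta(i+m\IZ)$, and $f_i(K_\lambda)=0$ for $\lambda\notin\delta V_i$. If $t\leq1-\eta$, then $x/\delta=\kappa(s)/\delta$ is admissible, and so
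\[
e_i\otimes\eins\leq f_i(K(s)(t))\leq q_i\otimes\eins.
\]
If $t\geq\eta$, then each $K_\lambda/\delta'=\kappa'(\lambda)/\delta'$ is admissible, and so
\[
\eins\otimes e_i\leq f_i'(K(s)(t))\leq\eins\otimes q_i.
\]
Since $F_i\leq f_i$ and $F_i\leq f_i'$, we obtain (1) and (2). A positive contraction acts as the identity on every projection that it dominates, which gives (3).
\end{proof}

Thus the first colour controls $F_i(K(s))$ near $t=0$, the second colour controls it near $t=1$, and both do on the overlap. We will be able to recover information only on the overlap. The following lemma serves to spread it over all of $\CZ$.

\begin{lemma}\label{spread}
There are a self-adjoint $J\in M_n\otimes M_{n+1}$ with $QJQ=0$, a projection $E\in M_n\otimes M_{n+1}$ with $QE=0$, and $v\in\overline{(\phi E)\CZ}$, such that
\[
y=\phi J+v+v^*
\]
has the following property. If $C\subset\CZ$ is a \cstar-subalgebra with $\phi\cdot(e_0\otimes e_0)\in C$ and $Cy\subset C$, then $\eins\in C$.
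\end{lemma}
\begin{proof}
Exactly $4m$ of the $N$ projections $e_i\otimes e_j$ lie below $Q$. The number $N$ is even and $4m\leq N/2$. So we can list all these projections as $E_{11},\dots,E_{NN}$ in such a way that $E_{11}=e_0\otimes e_0$ and those below $Q$ have odd indices. Extend the list to a system of matrix units $E_{jk}$, and put
\[
J=\sum_{j<N}(E_{j,j+1}+E_{j+1,j})\qquad\text{and}\qquad E=E_{NN}.
\]
Then $QJQ=0$ and $QE=0$. Consider the scalar functions
\[
\rho_0(t)=\bigl(3-\min(t,1-t)/\eta\bigr)_+,\qquad\psi(t)=\bigl(\min(t,1-t)-2\eta\bigr)_+,
\]
and $\rho=(\rho_0-1)_+$. The zero set of $\rho$ is $O=[2\eta,1-2\eta]$, and $\psi$ is supported in $O$. We have
\[
d_\tau(\rho_0)=6\eta<\frac{1-4\eta}{N}=d_\tau(\psi E).
\]
By \ref{facts}(2), there is $v\in\overline{(\psi E)\CZ}\subset\overline{(\phi E)\CZ}$ with $v^*v=\rho$.

Suppose that $C$ is as in the statement and $\eins\notin C$. Then $C$ is a proper ideal in $\Cs(\eins,y,C)$, so some state on $\CZ$ vanishes on $C$. Let $\CZ$ act on the GNS space $H$ of this state. The subspace
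\[
L=\{\zeta\in H\mid C\zeta=0\}
\]
is non-zero and invariant under $y$. Let $P$ be the projection onto the kernel of $\rho$. It commutes with $R$, and $Pv=v$ and $Pv^*=0$. As $\phi\geq\eta$ on $O$, the operator $\phi$ is invertible on $PH$. Hence the operators $T_{jk}=(\phi|_{PH})^{-1}P(\phi E_{jk})$ are matrix units with $\sum_jT_{jj}=P$.

Since $\phi E_{11}\in C$, we have $T_{11}L=0$. For $j<N$ we have $T_{jj}v=0=T_{jj}v^*$, so
\[
T_{jj}\,y=\phi\cdot(T_{j,j-1}+T_{j,j+1}),
\]
where $T_{1,0}=0$. If $T_{11},\dots,T_{jj}$ vanish on $L$, then this identity and $yL\subset L$ show that $T_{j,j+1}$ vanishes on $L$, and hence so does $T_{j+1,j+1}$. By induction, $PL=0$. For $\zeta\in L$ we conclude
\[
0=Py\zeta=(\phi J)P\zeta+v\zeta=v\zeta.
\]
Thus $\rho\zeta=0$, which means $\zeta=P\zeta=0$. This contradicts $L\neq0$.
\end{proof}

We can now carry out the perturbation. Note that $A$ is arbitrary here.

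\begin{prop}\label{perturb}
Let $A$ be a \cstar-algebra, $a,b\in A_\sa$ and $c\in A$. Suppose that $\{a,b,c\}$ has a pair of local units. Then for every $\eps>0$ there are $a',b'\in(A\otimes\CZ)_\sa$ with
\[
a'=_\eps a\otimes\eins,\qquad b'=_\eps b\otimes\eins,\qquad c\otimes\eins\in\Cs(a',b').
\]
\end{prop}
\begin{proof}
Let $(u,u')$ be a pair of local units. Put $c_1=u$, and choose positive generators $c_2,\dots,c_r$ of $A_0=\Cs(b,c)$. Note that $u$ acts as a unit on $A_0$. We apply \ref{twocolours} and \ref{spread} with $m=r+1$. Put
\[
a_1=K(a),\qquad W_i=F_i(a_1),\qquad w_i=\phi\cdot(e_{i0}\otimes e_{i0})\in R,
\]
and define $a'=(u'\otimes\eins)a_1$ and
\[
b'=b\otimes\eins+\gamma\Bigl(u\otimes y+\sum_{j=1}^rc_j\otimes(w_j+w_j^*)\Bigr).
\]
Here $\gamma>0$ is so small that $b'=_\eps b\otimes\eins$. By \ref{local}, we have $a'=_\eps a\otimes\eins$, and $B=\Cs(a',b')$ contains $W_ib'W_0$ for $1\leq i\leq r$.

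To compute these elements, we view each $W_i$ as a function from $[0,1]$ to $A^+\otimes M_n\otimes M_{n+1}$. It satisfies the three inequalities of \ref{twocolours}. Fix $1\leq i\leq r$.
\begin{itemize}
\item For every $t$, (1)  or (2) places $W_i(t)$ and $W_0(t)$ below orthogonal projections that commute with $A\otimes\eins$. Hence $W_i(b\otimes\eins)W_0=0$.
\item Where $\phi(t)\neq0$, both (1) and (2) apply, so $W_i(t)$ and $W_0(t)$ lie below $\eins\otimes Q$. Hence $W_i(u\otimes\phi J)W_0=0$. Likewise, $W_i$ and $W_0$ annihilate $\eins\otimes\phi E$, and so $W_i(u\otimes v)=0=(u\otimes v^*)W_0$. Altogether, $W_i(u\otimes y)W_0=0$.
\item Where $\phi(t)\neq0$, (1) and (3) give $W_k(t)(\eins\otimes e_j\otimes e_j)=\delta_{kj}\,\eins\otimes e_j\otimes e_j$ for all $k,j<m$. Hence $W_i(c_j\otimes w_j)W_0=\delta_{ij}\,c_j\otimes w_j$ and $W_i(c_j\otimes w_j^*)=0$.
\end{itemize}
We conclude that $W_ib'W_0=\gamma c_i\otimes w_i$. Therefore $B$ contains
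\[
b''=b\otimes\eins+\gamma u\otimes y\qquad\text{and}\qquad|c_i\otimes w_i|=c_i\otimes z_0\quad(1\leq i\leq r),
\]
where $z_0=\phi\cdot(e_0\otimes e_0)$. Now consider
\[
C=\{z\in\CZ\mid x\otimes z\in B\text{ for all }x\in A_0\}.
\]
This is a closed self-adjoint subspace of $\CZ$. It is a subalgebra because products span a dense subspace of $A_0$.

For $i\geq2$ and $k\geq0$, the algebra $B$ contains $(c_i\otimes z_0)(u\otimes z_0)^k=c_i\otimes z_0^{k+1}$. So it contains $c_i\otimes z_0^{1/l}$ for all $l\geq1$. Multiplying $l$ such elements, we see that $x\otimes z_0\in B$ for every monomial $x$ of length $l$ in $c_2,\dots,c_r$. Thus $z_0\in C$. Finally, for $x\in A_0$ and $z\in C$ we have
\[
\gamma x\otimes zy=(x\otimes z)\,b''-xb\otimes z\in B.
\]
Thus $Cy\subset C$. By \ref{spread}, we get $\eins\in C$, and so $c\otimes\eins\in B$.
\end{proof}

\begin{theorem}\label{main}
Let $A$ be a $\CZ$-stable \cstar-algebra. Then $\rr(A)\leq1$. If $A$ is separable, then $\gr(A)\leq1$, and the generators of $A$ form a dense $G_\delta$-set. In particular, $A$ is then singly generated.
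\end{theorem}
\begin{proof}
Suppose first that $A$ is separable. It has no characters, so it suffices to verify the condition of \ref{baire}. Let $a,b\in A_\sa$, $c\in A$ and $\eps>0$. After a perturbation, we may assume that $\{a,b,c\}$ has a pair of local units. Take $a',b'$ from \ref{perturb}, and take $\sigma$ from \ref{facts}(3) for the set $\{a,b,c\}$. Then
\[
\sigma(a')=_{2\eps}a,\qquad\sigma(b')=_{2\eps}b,\qquad c=_\eps\sigma(c\otimes\eins)\in\Cs(\sigma(a'),\sigma(b')).
\]
This proves all claims in the separable case.

In general, any two self-adjoint elements of $(A\otimes\CZ)^+$ lie in $(A_1\otimes\CZ)^+$ for some separable subalgebra $A_1\subset A$. By the above and \ref{baire}, they can be approximated there by self-adjoint $x,y$ with $x^2+y^2$ invertible. Hence $\rr(A)=\rr(A\otimes\CZ)\leq1$.
\end{proof}

Both bounds are optimal. An algebra of generator rank zero is commutative, and $\CZ$ itself does not have real rank zero.

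The proof uses no inductive limit structure of $A$, so it needs no classification theorem. The following was known for classifiable algebras by \cite{T2,T3}.

\begin{cor}\label{dimnuc}
Let $A$ be a simple, separable, non-elementary \cstar-algebra of finite nuclear dimension. Then a generic element of $A$ is a generator.
\end{cor}
\begin{proof}
By \cite{W} and \cite{Ti}, the algebra $A$ is $\CZ$-stable. Apply \ref{main}.
\end{proof}

\begin{rem}
According to \cite{OAI}, a separable \cstar-algebra of finite nuclear dimension is $\CZ$-stable as soon as it has no non-zero elementary ideal subquotients. With this result, \ref{dimnuc} extends to all such algebras, and they have real rank at most one.
\end{rem}

Since \ref{main} requires neither simplicity nor exactness, it also reaches large algebras that are not themselves of the form $A\otimes\CZ$.

\begin{cor}
Let $A$ be a separable $\CZ$-stable \cstar-algebra. Then its multiplier algebra $\mathcal M(A)$ and its corona $\mathcal M(A)/A$ have real rank at most one.
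\end{cor}
\begin{proof}
Farah and Szab\'o \cite{FS} showed that every separable subset of $\mathcal M(A)$ lies in a separable $\CZ$-stable \cstar-subalgebra. Given self-adjoint $a,b\in\mathcal M(A)$, apply \ref{main} to such a subalgebra containing $\eins$, $a$ and $b$. This gives $\rr(\mathcal M(A))\leq1$. The estimate passes to quotients.
\end{proof}

\begin{question}
Does every \cstar-algebra that is pure in the sense of \cite{W} have real rank at most one? Our argument needs a dimension drop algebra that almost commutes with two given self-adjoint elements, and purity alone does not provide one.
\end{question}

\end{document}
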